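\documentclass[11pt]{amsart}

\usepackage[a4paper,margin=30mm]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumitem,hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{problem}[theorem]{Problem}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\E}{\mathbb E}
\newcommand{\N}{\mathbb N}
\newcommand{\Q}{\mathbb Q}
\newcommand{\cF}{\mathcal F}
\newcommand{\cM}{\mathcal M}
\newcommand{\cN}{\mathcal N}
\newcommand{\cV}{\mathcal V}
\newcommand{\cI}{\mathcal I}
\newcommand{\cK}{\mathcal K}
\newcommand{\cL}{\mathcal L}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\Prob}{\operatorname{Prob}}
\newcommand{\supp}{\operatorname{supp}}

\title[Sums and long products in infinite fields]
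{An Infinite Partition Theorem\\ for Sums and Long Products in Fields}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that, for every $k$ and every finite colouring of an infinite
field, there is an infinite set $B$ such that all sums of $k$ distinct
elements of $B$ and all products of more than $k$ distinct elements of
$B$ have the same colour. We also show that the pairwise sums and
pairwise products of an infinite set can be made monochromatic, in any
characteristic. In particular, the obstruction that Hindman found in
$\N$ has no counterpart in $\Q$, a point raised by Hindman, Ivan and
Leader. As a further consequence, every additively syndetic subset of an
infinite field contains all finite products of an infinite set.
\end{abstract}

\maketitle

\section{Introduction}

A basic question of arithmetic Ramsey theory is how much additive and
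multiplicative structure one colour class must contain. For a subset $B$
of a commutative ring and $k\ge1$, write
\[
 B^{\oplus k}=\Big\{\sum_{b\in F}b:F\subseteq B,\ |F|=k\Big\},\qquad
 B^{\odot k}=\Big\{\prod_{b\in F}b:F\subseteq B,\ |F|=k\Big\}.
\]
By Hindman's theorem \cite{H74}, every finite colouring of $\N$ admits an
infinite $B$ with $\bigcup_kB^{\oplus k}$ monochromatic, and the same is
true for products.

For finite $B$ the two operations can be combined. After work of
Bergelson and Moreira \cite{BM}, Green and Sanders \cite{GS}, Moreira
\cite{M}, and Bowen and Sabok \cite{BS}, Alweiss \cite{A} obtained
arbitrarily large finite subsets of $\Q$ with monochromatic sums and
products. The same statement for $\N$ has been announced in \cite{O}.

Infinite sets behave differently. Hindman \cite{H84} constructed a finite
colouring of $\N$ in which $B^{\oplus2}\cup B^{\odot2}$ is not
monochromatic for any infinite $B$. Zhang and Zhuge \cite{ZZ} recently
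showed that $(B+C)\cup BC$ can be made monochromatic with two different
infinite sets $B,C\subseteq\N$. For a single set, one has to enlarge the
ring. Bergelson, Hindman and Leader \cite{BHL} found an infinite set with
monochromatic finite sums and products for measurable colourings of
$\mathbb R$, and gave a counterexample for the dyadic rationals. Hindman,
Ivan and Leader \cite{HIL} extended the counterexample to sets whose
denominators involve finitely many primes. They asked what happens for
arbitrary colourings of $\Q$ and $\mathbb R$, and in particular
\cite[Section~8]{HIL} whether the mechanism behind Hindman's colouring
exists in $\Q$. Their question leads to the following problem.

\begin{problem}[{cf.\ \cite[Sections~1 and~8]{HIL}}]\label{prob}
For which lengths does every finite colouring of $\Q$, or of another
infinite field, admit an infinite set whose sums and products of those
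lengths all have one colour?
\end{problem}

Our main result solves this for sums of any one length and products of
all greater lengths.

\begin{theorem}\label{thm:main}
Let $K$ be an infinite field and let $k\ge1$. For every finite colouring
of $K$ there is an infinite set $B\subseteq K^\times$ such that
\[
 B^{\oplus k}\cup\bigcup_{l>k}B^{\odot l}
\]
is monochromatic.
\end{theorem}

The case $k=1$ is the finite products theorem. The inequality $l>k$ marks
a real change in the problem: products of $k$ elements occur in the
expansion of $(b_1+\dots+b_k)^k$, so a colouring can tie them to the sum.
For $k=2$ we also treat this critical length.

\begin{theorem}\label{thm:pairs}
For every finite colouring of an infinite field $K$, of any
characteristic, there is an infinite set $B\subseteq K^\times$ such that
$B^{\oplus2}\cup B^{\odot2}$ is monochromatic.
\end{theorem}

We record two consequences.

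\begin{corollary}\label{cor:positive}
Both theorems hold for finite colourings of $\Q_{>0}$, with
$B\subseteq\Q_{>0}$.
\end{corollary}

\begin{corollary}\label{cor:syndetic}
If finitely many translates of $A$ cover an infinite field $K$, then
$A\supseteq\bigcup_{l\ge1}B^{\odot l}$ for some infinite $B\subseteq K$.
\end{corollary}

\begin{remark}
These results do not settle every case of Problem~\ref{prob}. We do not
decide $B^{\oplus k}\cup B^{\odot l}$ when $k\ge3$ and $2\le l\le k$, or
whether one set can satisfy both theorems for $k=2$. We do not consider
sums of several lengths at once.
\end{remark}

\subsection*{Overview of the proof}

We encode the colouring in a compact space on which the affine group of
$K$ acts. A measure invariant under the whole group is not adequate. If
$|x|$ is much larger than $|y|$ in $\Q$, then $\log|x+y|$ is close to
$\log|x|$, while $\log|xy|=\log|x|+\log|y|$. A colouring can exploit this
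to force $\log|b|\to0$ modulo $1$ along $B$, which is a null condition
for such a measure. There are four steps.

\begin{enumerate}
\item[\textbf{Step 1.}] \textbf{A maximal filter.}
We construct a filter of dilations and a translation-invariant measure
that is asymptotically invariant and recurrent along it. The members of
the filter are additively thick, and so are their sets of reciprocals.

\item[\textbf{Step 2.}] \textbf{Mixing dilations.}
The identity $s(x+t/s)=sx+t$ and multiple recurrence produce dilations
that connect any prescribed finite family of open sets.

\item[\textbf{Step 3.}] \textbf{Progressive sets.}
We build a compact family of limiting configurations of sums and
products, in which the products of length $k+1$ are unconstrained by the
sums of length $k$. This proves Theorem~\ref{thm:main}. The family is a
topological relative of the progressive measures of Kra, Moreira, Richter
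and Robertson \cite{KMRR}.

\item[\textbf{Step 4.}] \textbf{The critical length.}
We find a factor that controls $x+y$ when $x$, $y$ and $xy$ are observed,
and show that $xy$ is equidistributed on it over a much smaller factor.
This proves Theorem~\ref{thm:pairs}. We compare different factorizations
of one product, an idea that goes back to \cite{GS} and also appears in
\cite{ZZ}.
\end{enumerate}

\section{Proof of Theorem \ref{thm:main}}

\subsection{Preliminaries on Affine Actions and Means}

By passing to a subfield we may assume that $K$ is countable. Fix a
colouring $c:K\to\{1,\dots,r\}$. The affine group $\mathrm{Aff}(K)$ acts
on the compact metrizable space $X=\{1,\dots,r\}^{\mathrm{Aff}(K)}$ by
$(hx)(g)=x(gh)$. We write this action as $x\mapsto sx+t$, and use the
diagonal action on $X^n$. Define $\pi:K\to X$ by $\pi(a)(g)=c(ga)$, and
put $c(x)=x(\mathrm{id})$. Then
\[
 \pi(sa+t)=s\pi(a)+t,\qquad c(\pi(a))=c(a).
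\]

We identify means on $K$ with Radon probability measures on $\beta K$,
and ultrafilters with point masses. The map $\pi$ extends continuously to
$\beta K$. For means $m_1,m_2$ on $K^\times$ and a measure $\nu$ on a
compact $K^\times$-space, set
\[
 (m_1m_2)(f)=m_1\big(s\mapsto m_2(f(s\,\cdot))\big),\qquad
 (m_1\nu)(f)=m_1\big(s\mapsto\nu(f(s\,\cdot))\big).
\]
These products are associative, and are affine and weak-$*$ continuous in
$m_1$. Also $\pi_*(m_1m_2)=m_1(\pi_*m_2)$. By the Ellis--Numakura lemma,
every non-empty compact semigroup of means contains an idempotent.

A set $W\subseteq K$ is \emph{thick} if it contains a translate of every
finite set. A set $W\subseteq K^\times$ is \emph{doubly thick} if $W$ and
$W^{-1}$ are thick. A thick set contains all finite sums of some
sequence, so the IP Szemer\'edi theorem has the following special case.

\begin{theorem}[Furstenberg--Katznelson \cite{FK}]\label{thm:FK}
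Let $(K,+)$ act on a probability space by measure-preserving maps. If $A$
has positive measure, $F\subseteq K$ is finite and $W$ is thick, then
$\bigcap_{t\in F}(A-td)$ has positive measure for some $d\in W$.
\end{theorem}

\subsection{A Maximal Filter and an Asymptotically Invariant Measure}

Call a filter $\cF$ on $K^\times$ \emph{admissible} if every $W\in\cF$ is
doubly thick and satisfies
\[
 W^*:=\{s\in K^\times:s^{-1}W\in\cF\}\in\cF .
\]
The filter $\{K^\times\}$ is admissible, as is the union of a chain of
admissible filters. From now on $\cF$ is a maximal admissible filter.

\begin{lemma}\label{lem:max}
Let $K^\times$ act by homeomorphisms on a topological space containing
points $a,w$. Suppose that
\[
 W(O)=\{s\in W:sa\in O,\ sw\in O\}
\]
is doubly thick for every $W\in\cF$ and every open $O\ni w$. Then
$sa\to w$ along $\cF$.
\end{lemma}

\begin{proof}
The sets $W(O)$ generate a filter containing $\cF$. If $s\in W^*(O)$,
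then $s^{-1}W\in\cF$ and $w\in s^{-1}O$, and
$s^{-1}(W(O))=(s^{-1}W)(s^{-1}O)$. So this filter is admissible, and it
equals $\cF$.
\end{proof}

Let $\cN$ be the set of means giving mass one to every member of $\cF$,
and let $J$ be the set of ultrafilters in $\cN$. By admissibility, both
are compact semigroups. Let $\cM$ consist of the translation-invariant
means in $\cN$, and $\cM'$ of the means in $\cN$ whose image under
$s\mapsto1/s$ is translation-invariant. Double thickness and compactness
show that $\cM$ and $\cM'$ are non-empty. They are compact and convex.
Since dilations normalize translations,
\[
 \cN\cM\subseteq\cM,\qquad \cN\cM'\subseteq\cM'.
\]

For a non-empty closed translation-invariant set $Y\subseteq X$, put
$\omega(Y)=\bigcap_{W\in\cF}\overline{WY}$, and call $Y$ \emph{stable} if
$\omega(Y)\subseteq Y$. The set $\omega(Y)$ is again non-empty, closed
and translation-invariant. It is always stable, because
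$s\,\omega(Y)\subseteq\overline{WY}$ for $s\in W^*$.

By thickness, the compact set $J_+=\{q:q+t\in J\text{ for all }t\in K\}$
is non-empty. If $s\in W^*$ and $q\in J_+$, then $W$ belongs to
$sq+t=s(q+t/s)$ for every $t$. It follows that $\pi(J_+)$ is stable. By
Zorn's lemma, fix a minimal stable set $Z_0\subseteq\pi(J_+)$.

\begin{proposition}\label{prop:rho}
There is $m_0\in\cM$ such that the translation-invariant measure
$\rho=\pi_*m_0$ is supported in $Z_0$ and $s\rho\to\rho$ along $\cF$.
\end{proposition}

\begin{proof}
The compact set $J_+\cap\pi^{-1}(Z_0)$ carries a translation-invariant
probability measure. Hence the set of measures $\pi_*m$, $m\in\cM$, that
are supported in $Z_0$ is non-empty. It is compact and convex, and it is
$\cN$-invariant because $Z_0$ is stable. Choose a minimal non-empty
compact convex $\cN$-invariant subset $C$, and an extreme point
$\rho=\pi_*m_0$ of $C$.

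The sets $\cM\rho$ and $\cM'\rho$ are compact convex $\cN$-invariant
subsets of $C$, so both equal $C$. Take $m\in\cM$ with $m\rho=\rho$. The
image of $m$ under $q\mapsto q\rho$ is a probability measure on $C$ with
barycentre $\rho$. By extremality it is the point mass at $\rho$. Thus
$\{s\in W:s\rho\in O\}$ has $m$-mass one, and so is thick, for every
$W\in\cF$ and every open $O\ni\rho$. The same argument with $\cM'$ shows
that its set of reciprocals is thick. Apply Lemma~\ref{lem:max} with
$a=w=\rho$.
\end{proof}

\subsection{Multiplicative Recurrence}

\begin{proposition}\label{prop:P}
There is a positivity-preserving orthogonal projection $P$ on $L^2(\rho)$
with $P1=1$ such that, for $f\in C(X)$ and $g\in L^2(\rho)$,
\[
 \int f(sx)\overline{g(x)}\,d\rho(x)\longrightarrow\langle Pf,g\rangle
 \quad\text{along }\cF .
\]
In particular, $\lim_{\cF}\rho(A\cap s^{-1}A)\ge\rho(A)^2$ for every
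clopen $A\subseteq X$.
\end{proposition}

\begin{proof}
For $q\in J$ and $f\in C(X)$, let $P_qf$ be the weak limit of
$f(s\,\cdot)$ in $L^2(\rho)$ as $s\to q$. By
Proposition~\ref{prop:rho}, $P_q$ extends to a positivity-preserving
contraction fixing $1$. The map $q\mapsto P_q$ is continuous for the weak
operator topology, and $P_{pq}=P_qP_p$.

Let $\Delta_s$ be the law of $(sx,x)$ under $\rho$, and put
$\Delta_q=\lim_{s\to q}\Delta_s$ for any ultrafilter $q$ on $K^\times$.
If $K^\times$ acts on the first coordinate only, then
$\Delta_{sq}=s\Delta_q$. For $q\in J$ and continuous $f,g$,
\begin{equation}\label{eq:Delta}
 \Delta_{sq}(f\otimes\bar g)=\langle f(s\,\cdot),P_q^*g\rangle .
\end{equation}
Consider the closed set
\[
 L=\{q\in J_+:\Delta_{q+t}=\Delta_q\text{ for all }t\in K\}.
\]
Since $pq+t=\lim_{s\to p}s(q+t/s)$, we have $JL\subseteq L$.

We claim that $L\neq\varnothing$. Fix $W\in\cF$, a finite set $F\ni0$,
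functions $g_1,\dots,g_n\in C(X)$, and $\epsilon>0$. Closed balls of the
separable space $L^2(\rho)$ are weakly closed. So there is a closed set
$A\subseteq J$ with $m_0(A)>0$ on which each $P_q^*g_i$ varies by at most
$\epsilon$ in norm. Apply Theorem~\ref{thm:FK} to $(\beta K,m_0)$ and the
thick set $(W^*)^{-1}$. It gives $s\in W^*$ and $q$ with $q+t/s\in A$ for
all $t\in F$. For these $t$ we have $W\in sq+t$, and \eqref{eq:Delta}
gives
\[
 |\Delta_{sq+t}(f\otimes\bar g_i)-\Delta_{sq}(f\otimes\bar g_i)|
 \le\epsilon\|f\|_\infty\qquad(f\in C(X)).
\]
The claim follows by compactness.

Define $L'$ in the same way, with every $q+t$ replaced by
$(q^{-1}+t)^{-1}$, where $0^{-1}=0$. We have
$((sq)^{-1}+t)^{-1}=s(q^{-1}+ts)^{-1}$. So the preceding argument, with a
mean from $\cM'$ and the thick set $W^*$, shows that $L'$ is also a
non-empty closed left ideal of $J$.

Choose idempotents $e\in L$ and $e'\in L'$. Then $P_e$ and $P_{e'}$ are
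idempotent contractions, hence orthogonal projections. By von Neumann's
theorem on alternating projections, $(P_eP_{e'})^n$ and $(P_{e'}P_e)^n$
converge to the same orthogonal projection $P$. Taking cluster points of
$(e'e)^n$ and $(ee')^n$ gives $q\in L$ and $q'\in L'$ with
$P_q=P_{q'}=P$.

Put $a=\Delta_1$ and $w=\Delta_q$. If $p\in J$ and $P_p=P$, then $pa=w$
and $pw=\Delta_{pq}=w$. Therefore each set $W(O)$ of
Lemma~\ref{lem:max} belongs to $q+t$ and to $(q'^{-1}+t)^{-1}$ for all
$t$. It is thus doubly thick, and $\Delta_s\to\Delta_q$ along $\cF$. This
proves the convergence for continuous $g$, and the general case follows
by density. Finally, $\|P1_A\|_2^2\ge\rho(A)^2$.
\end{proof}

\subsection{Mixing Dilations}

Let $Z=\supp\rho$. This set is translation-invariant, and a clopen set
has positive measure exactly when it meets $Z$.

\begin{lemma}\label{lem:transitive}
If $U,V$ are clopen sets meeting $Z$, then every $W\in\cF$ contains an
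element $b$ with $\rho(U\cap b^{-1}V)>0$.
\end{lemma}

\begin{proof}
The set
\[
 Y=\{x\in Z_0:s(x+t)\notin V\text{ for all }s\in W^*,\ t\in K\}
\]
is closed and translation-invariant. If it were non-empty, $\omega(Y)$
would be a stable subset of $Z_0$ missing $V$, contrary to minimality.
Hence there are finite sets $S\subseteq W^*$ and $F\subseteq K$ such that
the open set $N=\bigcup_{s\in S,\,t\in F}(s^{-1}V-t)$ contains $Z_0$. By
stability,
\[
 W'=\{\alpha:\alpha Z_0\subseteq N,\ S\alpha\subseteq W\}\in\cF .
\]
Theorem~\ref{thm:FK} gives $\alpha\in W'$ such that
$U'=Z_0\cap\bigcap_{t\in F}(U-t/\alpha)$ has positive measure. For each
$x\in U'$ there is $(s,t)\in S\times F$ with
\[
 s\alpha(x+t/\alpha)=s(\alpha x+t)\in V .
\]
One pair $(s,t)$ serves a set of $x$ of positive measure. Take
$b=s\alpha$.
\end{proof}

For a finite family $\cV$ of clopen sets meeting $Z$, call
$b\in K^\times$ \emph{$\cV$-mixing} if $\rho(V\cap b^{-1}V')>0$ for all
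$V,V'\in\cV$.

\begin{proposition}\label{prop:mixing}
For every such $\cV$ and every clopen $U$ meeting $Z$, there are
infinitely many $\cV$-mixing $b$ with $\pi(b)\in U$.
\end{proposition}

\begin{proof}
Let $W$ be the set of $s$ with $\rho(s^{-1}V)>0$ for all
$V\in\cV\cup\{U\}$. It contains $1$. Say that $s$ \emph{links} $(V,V')$
if $\rho(V\cap s^{-1}V')>0$. For $s\in W$, let $W_s$ be the set of $s'$
such that $ss'\in W$ and $ss'$ links every pair in $\cV^2$ that $s$
links. Then $W_s\in\cF$, by Proposition~\ref{prop:rho} and by
Proposition~\ref{prop:P} applied to the sets $V\cap s^{-1}V'$.

Given any further pair $(V,V')$, Lemma~\ref{lem:transitive} applied to
$V$ and $s^{-1}V'$ gives $s'\in W_s$ such that $ss'$ links it too. After
finitely many steps we reach a $\cV$-mixing $s\in W$. The set
$\{s'\in W_s:\pi(s')\in s^{-1}U\}$ has $m_0$-mass $\rho(s^{-1}U)>0$, so
it is infinite. Take $b=ss'$ with $s'$ in this set.
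\end{proof}

\subsection{Progressive Sets and the Proof of the Main Theorem}

A \emph{state of order $j$} is a point
\[
 \mathbf x=(x_1,\dots,x_j;\,y_2,\dots,y_{j+1})\in Z^{2j},
 \qquad\text{with the convention }y_1=x_1 .
\]
The coordinate $x_i$ will record sums of $i$ elements, and $y_i$ products
of $i$ elements. A \emph{box} is a product
$\mathbf U=U_1\times\dots\times U_j\times V_2\times\dots\times V_{j+1}$
of clopen subsets of $X$. A point $\mathbf x\in\mathbf U$ is
\emph{$(b,\mathbf U)$-compatible} if
\begin{equation}\label{eq:compatible}
 \pi(b)\in U_1,\qquad x_i+b\in U_{i+1}\ \ (1\le i<j),\qquad
 by_i\in V_{i+1}\ \ (1\le i\le j).
\end{equation}
Note that $y_{j+1}$ does not occur in \eqref{eq:compatible}.

\begin{definition}
A non-empty closed set $D$ of states of order $j$ is \emph{progressive}
if the following two conditions hold.
\begin{enumerate}[label=\textup{(\roman*)}]
\item $D=C\times Z$ for some $C$, the second factor being the coordinate
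$y_{j+1}$.
\item For every box $\mathbf U$ meeting $D$, every $\cV$ and every finite
$F\subseteq K$, there are a $\cV$-mixing $b\notin F$ and a
$(b,\mathbf U)$-compatible state in $D$.
\end{enumerate}
\end{definition}

\begin{proposition}\label{prop:progressive}
There is a progressive set of every order.
\end{proposition}

\begin{proof}
By Proposition~\ref{prop:mixing}, $Z^2$ is progressive of order $1$.
Suppose that $D$ is progressive of order $j$.

Let $D'$ consist of the pairs $(\mathbf x,x_{j+1})\in D\times Z$ with the
following property: for every box $\mathbf U\ni\mathbf x$, every clopen
$U_{j+1}\ni x_{j+1}$, and all $\cV$ and $F$, there are a $\cV$-mixing
$b\notin F$ and a $(b,\mathbf U)$-compatible $\mathbf x'\in D$ with
$x'_j+b\in U_{j+1}$. The set $D'$ is closed. It projects onto $D$.
Indeed, for fixed $\mathbf x\in D$, choose $b$ and $\mathbf x'$ for each
triple $(\mathbf U,\cV,F)$ with $\mathbf x\in\mathbf U$, and let
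$x_{j+1}$ be a cluster point of the net $x_j'+b\in Z$.

By Zorn's lemma, there is a minimal closed set $C'\subseteq D'$ that
projects onto $D$. We show that $C'\times Z$, with new coordinates
$x_{j+1}$ and $y_{j+2}$, is progressive.

Suppose that $\mathbf U\times U_{j+1}\times V_{j+2}$ meets $C'\times Z$.
By minimality, the compact set $C'\setminus(\mathbf U\times U_{j+1})$
does not project onto $D$. So there is a box
$\mathbf U'\subseteq\mathbf U$ meeting $D$ such that every point of $C'$
above $\mathbf U'$ has $x_{j+1}\in U_{j+1}$. Let $V'_{j+1}$ be the last
factor of $\mathbf U'$. Given $\cV$ and $F$, add $V'_{j+1}$ and $V_{j+2}$
to $\cV$. Applying the definition of $D'$ at a point of $C'$ above
$\mathbf U'$, we obtain a $\cV$-mixing $b\notin F$ and a
$(b,\mathbf U')$-compatible $\mathbf x'\in D$ with $x_j'+b\in U_{j+1}$.

Now replace the last coordinate of $\mathbf x'$ by a point of
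$Z\cap V'_{j+1}\cap b^{-1}V_{j+2}$. By (i), the new state lies in $D$,
and it retains the properties just listed. Lift it to $C'$, and append
any $y_{j+2}\in Z\cap V_{j+2}$. The lift has $x_{j+1}\in U_{j+1}$ by the
choice of $\mathbf U'$. The resulting state is compatible with $b$ and
the given box.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Let $D$ be progressive of order $k$. Let $E\subseteq X$ be a colour class
that contains the coordinate $x_k$ of some state in $D$. Then $E$ meets
$Z$. So the box $\mathbf U^{(0)}$ with $U_k=V_{k+1}=E$, and all other
factors equal to $X$, meets $D$.

Suppose that $\mathbf U^{(n-1)}$ meets $D$. Choose a
$\{V^{(n-1)}_{k+1}\}$-mixing $b_n\notin\{b_1,\dots,b_{n-1}\}$ for which
$D$ contains a $(b_n,\mathbf U^{(n-1)})$-compatible state. Let
$\mathbf U^{(n)}$ be the set of $(b_n,\mathbf U^{(n-1)})$-compatible
points that also satisfy $b_ny_{k+1}\in V^{(n-1)}_{k+1}$. This is a box
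inside $\mathbf U^{(n-1)}$. It meets $D$, by (i) and the mixing property.

Let $n_1>n_2>\dots>n_l$. We have $\pi(b_{n_1})\in U_1^{(n_1-1)}$. Since
the boxes decrease, induction on $l$ gives
\begin{align*}
 \pi(b_{n_1}+\dots+b_{n_l})&\in U_l^{(n_l-1)} &&(1\le l\le k),\\
 \pi(b_{n_1}\cdots b_{n_l})&\in V_{\min\{l,k+1\}}^{(n_l-1)} &&(l\ge2).
\end{align*}
Thus, for $B=\{b_1,b_2,\dots\}$, the map $\pi$ sends $B^{\oplus k}$ and
every $B^{\odot l}$ with $l>k$ into $E$.
\end{proof}

\section{Proof of Theorem \ref{thm:pairs}}

\subsection{Reciprocal Averages}

We keep $\cF$, $m_0$, $\rho$ and $P$. The set $\cM'm_0$ is a compact
semigroup, so it contains an idempotent $m$. Then $m\in\cM$ and
$\pi_*m=\rho$. We write $\E_y$, $\E_t$, $\E_h$ for averages with respect
to $m$. By construction,
\begin{equation}\label{eq:vd}
 \E_y\,\phi(y)=\E_d\,\E_v\,\phi(v/d),
\end{equation}
where $\E_d$ and $\E_v$ are two further translation-invariant means.

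We write the dual group $\widehat K$ additively, and put
$(s\xi)(t)=\xi(st)$. Every translation-invariant mean satisfies
$\E_t\widehat\sigma(t)=\sigma(\{0\})$ for complex measures $\sigma$ on
$\widehat K$. It also satisfies van der Corput's inequality
$\|\E_tu_t\|^2\le\E_h\E_t\langle u_{t+h},u_t\rangle$ for bounded families
in a Hilbert space.

The next lemma gives cancellation between $y$ and $1/y$. For
multiplicatively invariant averages over $\Q$, cancellation of this kind
follows from the Bj\"orklund--Fish classification of measures invariant
under reciprocal scaling; see \cite[Section~2]{GL}. Our mean need not be
multiplicatively invariant, and we use \eqref{eq:vd} instead.

\begin{lemma}\label{lem:recip}
\begin{enumerate}[label=\textup{(\alph*)}]
\item If a finite positive measure $\sigma$ on $\widehat K^2$ gives no
mass to $\{0\}\times\widehat K$, then
$\E_y\int\eta(ty)\chi(t/y)\,d\sigma(\eta,\chi)=0$ for $t\ne0$.
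\item For a finite positive measure $\sigma$ on $\widehat K$, the number
$\E_y\widehat\sigma(t/y)$ is the same for all $t\ne0$.
\item For such a measure,
$|\E_t\E_y\widehat\sigma(t-t/y^2)|\le\sigma(\{0\})$.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) Let $\sigma'$ be the average over $v$ of the images of $\sigma$ under
$(\eta,\chi)\mapsto(tv\eta,t\chi/v)$. Its first marginal is a multiple of
Haar measure. We must show that
$\E_d\int\eta(1/d)\chi(d)\,d\sigma'=0$. Two applications of van der
Corput's inequality, with shifts $a$ and $b$, remove $\chi$ and replace
$1/d$ by
\[
 \frac{ab(2d+a+b)}{d(d+a)(d+b)(d+a+b)} .
\]
If $a,b,a+b\ne0$, this is non-zero for all but finitely many $d$, and the
integral then vanishes.

(b) Averaging over $v$ first leaves
$\E_d\widehat{\sigma'}(td)=\sigma'(\{0\})$, for a measure $\sigma'$ that
does not depend on $t$.

(c) Let $\sigma'$ be the average over $v$ of the images of $\sigma$ under
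$\chi\mapsto(\chi,\chi/v^2)$. The expression to be estimated is
$\E_t\E_d\int\chi(t)\overline{\eta(td^2)}\,d\sigma'(\chi,\eta)$. The part
where $\eta=0$ contributes $\sigma'(\{(0,0)\})\le\sigma(\{0\})$. If
$\operatorname{char}K\ne2$, the other part vanishes for each $t\neq0$ by
van der Corput's inequality.

If $\operatorname{char}K=2$, then $d\mapsto\eta(td^2)$ is a character.
The other part is then bounded by
$\E_t\int_{\eta\ne0}1_{H_\eta}(t)\,d\sigma'$, where
$H_\eta=\{t:\eta(td^2)=1\text{ for all }d\}$. This is the mean of a
positive definite function, so it may be computed along a F\o lner
sequence. Each $H_\eta$ is a proper subspace over the infinite field of
squares, and so has density zero. The mean is therefore zero.
\end{proof}

To take limits in $y$ of measurable functions, we use the following
construction. Let $(Y,\mu)$ be a probability space. The bounded families
$(u_y)_{y\in K^\times}$ in $L^\infty(\mu)$ form a commutative
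$C^*$-algebra with the state $\E_y\int u_y\,d\mu$. Let $Y^*$ be its
spectrum, with the corresponding probability measure. A family of
measurable maps from $Y$ to a compact metrizable space defines a random
variable on $Y^*$, compatibly with continuous operations. If $(K,+)$ acts
on $(Y,\mu)$, then
\[
 S_t:z\mapsto z+ty,\qquad T_t:z\mapsto z+t/y
\]
induce commuting measure-preserving actions on $Y^*$.

For $(Y,\mu)=(X^n,\rho^n)$, the random variable $yz$ has law $\mu$ by
Proposition~\ref{prop:rho}. For measurable $G$, the symbol $G(yz)$ always
means composition with this random variable. Note that $T_t$ takes $yz$
to $yz+t$.

\subsection{Dilating Eigenvalues}

Let $(K,+)$ act on a standard probability space, with invariant
$\sigma$-algebra $\cI$. An \emph{eigenfunction} is a bounded function
$\Phi$ with
\[
 \Phi(z+t)=\xi(z)(t)\,\Phi(z),
\]
where the \emph{eigenvalue} $\xi$ is an invariant measurable map to
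$\widehat K$. The closed span of the eigenfunctions is $L^2(\cZ)$, where
$\cZ$ is the maximal compact extension of $\cI$. Write
$\partial_hF=F(\cdot+h)\overline F$. By the Furstenberg--Zimmer dichotomy
\cite{F,Z}, a bounded function $F$ satisfies
\begin{equation}\label{eq:U2}
 \E(F\mid\cZ)=0\iff\E_h\|\E(\partial_hF\mid\cI)\|_2^2=0 .
\end{equation}
See \cite{FH} for eigenfunctions in this non-ergodic sense. By
\eqref{eq:U2}, $\E(F\mid\cZ)$ is unchanged on passing to an extension.

For the rest of this subsection, $(Y,\mu)=(X^n,\rho^n)$.

\begin{definition}
An invariant measurable map $\xi:Y\to\widehat K$ is \emph{dilating} if
there is a probability measure $\tilde\mu$ on
$\tilde Y=Y\times\widehat K^{\N}$, projecting to $\mu$ and invariant
under $(z,\eta)\mapsto(z+t,\eta)$, such that almost surely on
$\tilde Y^*$,
\[
 \xi(yz)\in\{y\eta_1,y\eta_2,\dots\}.
\]
\end{definition}

The zero map is dilating. By taking relatively independent joinings, we
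see that dilating maps are closed under sums, differences, pullback by
coordinate projections, and patching over countable invariant partitions.
In particular, each invariant $\xi$ has a largest invariant set $Y_\xi$,
up to null sets, such that $\xi1_{Y_\xi}$ is dilating.

\begin{lemma}\label{lem:zeroone}
Almost surely on $Y^*$, if $\xi(yz)=y\xi(z)$ then $z\in Y_\xi$.
\end{lemma}

\begin{proof}
Let $K^\times$ act diagonally on $Y\times\widehat K^j$, and put
$\iota(z,\eta)=(z,\xi(z),\eta)$. Define $\mu_0=\mu$ and
$\mu_{j+1}=m(\iota_*\mu_j)$. These measures are invariant under
translation of $z$. They satisfy $m\mu_j=\mu_j$, because $m\mu=\mu$ and
$m$ is idempotent. Consequently, deleting either the first or the last
$\eta$-coordinate takes $\mu_{j+1}$ to $\mu_j$. The projective limit
$\tilde\mu$ on $\tilde Y$ is therefore invariant under the shift of
$\eta$, and
\[
 \tilde\mu=m\tilde\mu=m(\iota_*\tilde\mu).
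\]
Let $A=\{(z,\eta):\xi(z)=\eta_j\text{ for some }j\}$, and let
$Y'=\{z:\tilde\mu(A\mid z)=1\}$. The set $Y'$ is invariant. Since
$m\tilde\mu=\tilde\mu$, adding $0$ to the list $\eta$ shows that
$\xi1_{Y'}$ is dilating. So $Y'\subseteq Y_\xi$.

On $\tilde Y^*$, the sequence $(yz,y\xi(z),y\eta_1,y\eta_2,\dots)$ has
law $\tilde\mu$. Let $\mathcal E$ be the event $\xi(yz)=y\xi(z)$. By
Poincar\'e recurrence for the shift, almost surely on $\mathcal E$ we
have $y\eta_j=y\xi(z)$ for some $j$. Conditionally on
$\eta_j\ne\xi(z)$, the variable $y(\eta_j-\xi(z))$ is Haar distributed,
hence almost surely non-zero. Thus $(z,\eta)\in A$ almost surely on
$\mathcal E$. The event $\mathcal E$ comes from $Y^*$, which is
conditionally independent of $\eta$ given $z$. Hence
\[
 0=\int1_{\mathcal E}\,1_{A^c}(z,\eta)
  =\int1_{\mathcal E}\,\tilde\mu(A^c\mid z),
\]
and $z\in Y'$ almost surely on $\mathcal E$.
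\end{proof}

\begin{lemma}\label{lem:product}
Let $\Psi$ be an eigenfunction on $Y$ whose eigenvalue $\xi$ is dilating
and is non-zero almost everywhere on $\{\Psi\ne0\}$. If
$H\in L^\infty(\mu)$ and $\kappa\in L^\infty(Y^*)$ is $T$-invariant, then
\[
 \int_{Y^*}\kappa\,H(z)\Psi(yz)=0 .
\]
\end{lemma}

\begin{proof}
Work on $\tilde Y^*$. Let $\mathcal E_j$ be the event that $j$ is the
least index with $\xi(yz)=y\eta_j$. These events are $T$-invariant and
partition the space. Applying $T_t$ gives
\[
 \int_{\mathcal E_j}\kappa\,H(z)\Psi(yz)
 =\int_{\mathcal E_j}\kappa\,\Psi(yz)\,u_t,\qquad
 u_t=1_{\eta_j\ne0}\,\eta_j(ty)H(z+t/y).
\]
The function
$(a,b)\mapsto\int_{\eta_j\ne0}\eta_j(a)H(z+b)\overline{H(z)}\,d\tilde\mu$
is positive definite on $K^2$, and its spectral measure gives no mass to
$\{0\}\times\widehat K$. By Lemma~\ref{lem:recip}(a), the bounded family
$(u_t)$ is orthogonal. The integral does not depend on $t$, so it is zero
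by Bessel's inequality.
\end{proof}

\subsection{Controlling the Sum}

\begin{proposition}\label{prop:sum}
Let $(Y,\mu)=(X^2,\rho^2)$ and $F,G,H\in L^\infty(\mu)$. If $F$ is
orthogonal to all eigenfunctions with dilating eigenvalue, then
\[
 I(F):=\int_{Y^*}H(z)F(z+y)G(yz)=0 .
\]
\end{proposition}

\begin{proof}
Assume that $|G|,|H|\le1$. In Steps 1 and 2, $F$ denotes an arbitrary
bounded function.

\noindent\textbf{Step 1: Two factorizations.}
Put $H'=H(yz)\overline{H(z)}$. We claim that
\begin{equation}\label{eq:R}
 |I(F)|^2\le|R(F)|,\qquad
 R(F):=\E_t\int_{Y^*}H'\,F(yz+t)\overline{F(z+ty)} .
\end{equation}
By bounded approximation in $L^2$, we may assume that $F,G,H$ are
continuous. Integrate over $z$, and then average over $a_n,\dots,a_1$
with respect to $m$, in that order. Set
\[
 u_j=H(a_{j+1}\cdots a_nz)\,F(a_{j+1}\cdots a_nz+a_1\cdots a_j)
 \qquad(1\le j\le n).
\]
Since $m\mu=\mu$ and $mm=m$, each $u_jG(a_1\cdots a_nz)$ has average
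$I(F)$, and each $u_i\overline{u_j}$ with $i<j$ has average $R(F)$. Apply
the Cauchy--Schwarz inequality to $n^{-1}\sum_ju_j$ and let
$n\to\infty$.

\noindent\textbf{Step 2: Reduction to $\cZ$.}
Since $|I(F)|\le\|F\|_1$, we have $I(F)=\langle F,D\rangle$ for a bounded
function $D$. We show that $F_0=D-\E(D\mid\cZ)$ is zero.

Let $\theta$ be the average over $t$ of the laws of
\[
 \Big(yz+t,\ \big(F_0(z+(t+j)y)\big)_{j\in K},\ H'\Big).
\]
It is a measure on a compact space $\Omega$, whose coordinates we call
$(z,w,\phi)$. It is invariant when $K$ translates $z$, shifts $w$ and
fixes $\phi$. Its first marginal is $\mu$, and
$R(F_0)=\int\phi F_0(z)\overline{w_0}\,d\theta$.

The moments of $w$ have the form $\E_y\int\prod_iF_i(z+t_iy)\,d\mu$ with
bounded $F_i$. Such averages converge along every F\o lner sequence in
$(K,+)$ \cite{ZK}, so all invariant means give them the same value. Hence
the law of $w$ is invariant under $(w_j)\mapsto(w_{sj})$ for every
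$s\ne0$. These maps fix $w_0$ and normalize the shift. They therefore fix
$w^\circ=w_0-\E(w_0\mid\cZ)$, and
\begin{equation}\label{eq:beta}
 \beta(a,b):=\int\partial_b\partial_aw^\circ\,d\theta
 \quad\text{satisfies}\quad\beta(sa,sb)=\beta(a,b).
\end{equation}

Put $F_1=\E_\theta(\bar\phi w^\circ\mid z)$. The functions $F_0(z)$ and
$\bar\phi w^\circ$ are orthogonal to $L^2(\cZ)$ on $\Omega$. So
$\E(F_1\mid\cZ)=0$, and
\[
 I(F_1)=\langle F_1,F_0\rangle
 =\int\bar\phi\,w_0\overline{F_0(z)}\,d\theta=\overline{R(F_0)} .
\]
Also $I(F_0)=\|F_0\|_2^2$. By \eqref{eq:R}, used twice, it suffices to
prove that $R(F_1)=0$.

By the definition of $F_1$,
\[
 R(F_1)=\E_t\int_{\Omega^*}H'\phi\cdot
 T_t\big(F_1(yz)\big)\cdot S_t\overline{w^\circ}.
\]
Apply van der Corput's inequality in $t$, compose with $T_{-t}$, and use
the mean ergodic theorem for $S_tT_{-t}$. For a constant $C$, this gives
\[
 |R(F_1)|^2\le C\,\E_h\big|\E_t\E_y\beta(hy,ty-t/y)\big|^{1/2}.
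\]
By \eqref{eq:beta}, $\beta(hy,ty-t/y)=\widehat{\sigma_h}(t-t/y^2)$, where
$\sigma_h$ is the spectral measure of $\partial_hw^\circ$. So
Lemma~\ref{lem:recip}(c) bounds the right side by
$C\,\E_h\|\E(\partial_hw^\circ\mid\cI)\|_2$. This is zero by
\eqref{eq:U2}. Thus $I(F)=I(\E(F\mid\cZ))$ for all $F$.

\noindent\textbf{Step 3: Eigenfunctions.}
Each eigenfunction with eigenvalue $\xi$ is the sum of its restrictions
to $Y_\xi$ and to the complement. The first restriction has the dilating
eigenvalue $\xi1_{Y_\xi}$. Let $\Phi$ be the second. Outside $Y_\xi$, the
map $\xi$ differs almost everywhere from any given dilating map. So
$\Phi$ is orthogonal to all eigenfunctions with dilating eigenvalue.
Moreover,
\[
 R(\Phi)=\int_{\{\xi(yz)=y\xi(z)\}}H'\,\Phi(yz)\overline{\Phi(z)}=0
\]
by Lemma~\ref{lem:zeroone}, so $I(\Phi)=0$. For $F$ as in the statement,
$\E(F\mid\cZ)$ lies in the closed span of such functions $\Phi$.
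\end{proof}

\subsection{Matching the Two Colours}

A \emph{slice} is a function on $X$ of the form
\[
 x\mapsto\int\Phi(x,x')a(x')\,d\rho^n(x'),
\]
where $a$ is bounded and $\Phi$ is an eigenfunction on $X\times X^n$ with
dilating eigenvalue. Products and conjugates of slices are slices, and so
are constants. Their closed span is therefore $L^2(\cL)$ for a
$\sigma$-algebra $\cL$. Let $L^2(\cK)$ be the closed span of the
eigenfunctions on $X$ with constant eigenvalue. If $e$ is one of these,
then $e\otimes\bar e$ is invariant, so $e$ is a slice. Hence
$\cI\subseteq\cK\subseteq\cL$.

Fix a clopen set $U$ and a Borel set $V$ in $X$, both of positive
measure. For $f,g\in L^2(\rho)$, define
\[
 \Lambda(f,g)=\int_{X^*}1_U(\pi(y))\,1_V(x)\,f(x+y)\,g(yx).
\]
Then $|\Lambda(f,g)|\le\|f\|_2\|g\|_2$.

\begin{proposition}\label{prop:chain}
\begin{enumerate}[label=\textup{(\alph*)}]
\item $\Lambda(f,g)=\Lambda(\E(f\mid\cL),g)$ for all $f,g$.
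\item $\Lambda(f,g)=\Lambda(f,\E(g\mid\cK))$ for $f,g\in L^2(\cL)$.
\item $\Lambda(f,g)=\Lambda(f,\E(g\mid\cI))$ for $f,g\in L^2(\cK)$.
\item $\Lambda(1_E,1_E)\ge\rho(U)\rho(V\cap E)^2$ for $E\in\cI$.
\end{enumerate}
\end{proposition}

\begin{proof}
(a) Let $g$ be continuous, and let $f$ be bounded and orthogonal to all
slices. Then $f\otimes\bar f$ is orthogonal to all eigenfunctions on
$X^2$ with dilating eigenvalue. The Cauchy--Schwarz inequality in $y$
gives $|\Lambda(f,g)|^2\le I(f\otimes\bar f)$, with $H=1_{V\times V}$ and
$G=g\otimes\bar g$. Apply Proposition~\ref{prop:sum}.

(b) We may assume that $f$ and $g$ are slices, defined by $(\Phi,a)$ and
$(\Psi,a')$, with eigenvalues $\xi(x,x')$ and $\zeta(x,x'')$. The law of
$\zeta(\cdot,x'')$ is an invariant function of $x''$. So its atoms can be
listed by invariant measurable maps $\zeta_j(x'')$, $j\ge1$. Accordingly
$\Psi=\Psi_0+\sum_{j\ge1}\Psi_j$, where $\Psi_j$ is the restriction of
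$\Psi$ to $\{\zeta=\zeta_j\}$ and $\Psi_0$ is its restriction to the
remaining invariant set.

For $j\ge1$, the kernel
$\int\Psi_j(x_1,x'')\overline{\Psi_j(x_2,x'')}\,dx''$ is invariant. It
defines a compact self-adjoint operator commuting with translations. The
closure of its range lies in $L^2(\cK)$ and contains the slices of
$\Psi_j$.

The function $\Psi^{(2)}=\Psi_0(x_1,x'')\overline{\Psi_0(x_2,x'')}$ has
the dilating eigenvalue $\zeta(x_1,x'')-\zeta(x_2,x'')$, which is
non-zero almost everywhere on $\{\Psi^{(2)}\neq0\}$. So $\Psi^{(2)}$ is
orthogonal to $e(x_1)\overline{e(x_2)}$ whenever $e$ has constant
eigenvalue. It follows that slices of $\Psi_0$ are orthogonal to
$L^2(\cK)$. It remains to prove that $\Lambda(f,g)=0$ when
$\Psi=\Psi_0$.

We have $f(x+y)=\int\xi(x,x')(y)\Phi(x,x')a(x'+y)\,dx'$. Since
$y\rho\to\rho$, we may also replace $g(yx)$ by
$\int\Psi(yx,yx'')a'(yx'')\,dx''$. The Cauchy--Schwarz inequality in
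$(y,x',x'')$ then gives
\[
 |\Lambda(f,g)|^2\le\|a\|_\infty^2\|a'\|_\infty^2
 \int_{Y^*}\kappa\,H(z)\Psi^{(2)}(yz),
\]
where $Y$ is the power of $X$ with points $z=(x_1,x_2,x',x'')$, and
\[
 H(z)=1_V(x_1)1_V(x_2)\Phi(x_1,x')\overline{\Phi(x_2,x')},\qquad
 \kappa=\big(\xi(x_1,x')-\xi(x_2,x')\big)(y).
\]
To be precise, this inequality is obtained first for arbitrary continuous
$\Psi$ and $a'$, and extends by bounded approximation in $L^2$. The
function $\kappa$ is $T$-invariant, so the integral vanishes by
Lemma~\ref{lem:product}.

(c) It suffices to show that $\Lambda(f,g)=0$ when $f$ and $g$ have
constant eigenvalues $\xi$ and $\zeta\ne0$. Applying $T_t$ gives
\[
 \Lambda(f,g)=\int_{X^*}1_U(\pi(y))\,\xi(y)\,g(yx)\,u_t,\qquad
 u_t=\zeta(t)\,(1_Vf)(x+t/y).
\]
By Lemma~\ref{lem:recip}(b), $\langle u_{t+h},u_t\rangle$ is a fixed
multiple of $\zeta(h)$ for $h\ne0$. So $\E_tu_t=0$ by van der Corput's
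inequality.

(d) By Proposition~\ref{prop:P},
$\Lambda(1_E,g)=\rho(U)\langle Pg,1_{V\cap E}\rangle$ for continuous $g$,
and hence for all $g$. Finally,
$\langle P1_E,1_{V\cap E}\rangle\ge\|P1_{V\cap E}\|_2^2\ge\rho(V\cap E)^2$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:pairs}]
Let $\lambda$ be the measure on pairs $(u,v)\in X^2$ with
$\int f(u)g(v)\,d\lambda=\Lambda(f,g)$. Both marginals are at most
$\rho$. We first show that $\lambda\{c(u)=c(v)\}>0$.

Put $c_0=c$ and $(\mathcal A_1,\mathcal A_2,\mathcal A_3)=(\cL,\cK,\cI)$.
Define finite $\mathcal A_j$-measurable colourings by
\[
 c_j(x)=\{i:\E(1_{\{c_{j-1}=i\}}\mid\mathcal A_j)(x)>0\}.
\]
Then $c_{j-1}(x)\in c_j(x)$ almost everywhere. Suppose that
$c_0(u)\ne c_0(v)$ for $\lambda$-almost every $(u,v)$. By
Proposition~\ref{prop:chain}(a), $c_0(v)\notin c_1(u)$ almost everywhere,
so $c_1(u)\ne c_1(v)$. By (b), $c_1(u)\notin c_2(v)$, so
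$c_2(u)\ne c_2(v)$. In the same way (c) gives $c_3(u)\ne c_3(v)$. This
contradicts (d), applied to a class $E$ of $c_3$ with
$\rho(V\cap E)>0$.

For $y\ne0$, let $G_y$ be the clopen set $\{x:c(x+y)=c(yx)\}$. We have
shown that
\[
 \E_y\,1_U(\pi(y))\,\rho(V\cap G_y)>0
\]
for every $V$ of positive measure. Hence, for each clopen $U$ meeting $Z$
and each finite $F\subseteq K$, the union of the sets $G_y$ with
$\pi(y)\in U$ and $y\notin F$ has full measure. There are countably many
pairs $(U,F)$, so some $z\in Z$ lies in all these unions.

Start with $U_0=X$. Given a clopen $U_{n-1}\ni z$, choose
$b_n\notin\{b_1,\dots,b_{n-1}\}$ with $\pi(b_n)\in U_{n-1}$ and
$z\in G_{b_n}$. Put $i_n=c(b_nz)$ and
\[
 U_n=\{x\in U_{n-1}:c(x+b_n)=c(b_nx)=i_n\}.
\]
For $n'>n$ we have $\pi(b_{n'})\in U_n$, so
$c(b_n+b_{n'})=c(b_nb_{n'})=i_n$. Let $B$ consist of the terms of an
infinite subsequence on which $i_n$ is constant.
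\end{proof}

\section{Applications}

\begin{proof}[Proof of Corollary~\ref{cor:positive}]
Give all non-positive rationals one new colour, and apply either theorem.
Pass to an infinite subset of $B$ whose elements have the same sign. The
monochromatic set contains products of even length, which are positive.
So its colour is not the new one, and the sums in it are positive too.
Hence $B\subseteq\Q_{>0}$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:syndetic}]
Suppose that $A+F=K$ with $F$ finite. Passing to a countably infinite
subfield containing $F$, we may assume that $K$ is countable. Colour $K$
by membership of $A$, and let $U_0\subseteq X$ be the clopen set
corresponding to $A$. Then $U_0+F$ contains the closure of $\pi(K)$, so
$\rho(U_0)>0$.

Given a clopen $U_{n-1}$ of positive measure,
Proposition~\ref{prop:mixing} provides a new element $b_n$ such that
$\pi(b_n)\in U_{n-1}$ and $U_n=U_{n-1}\cap b_n^{-1}U_{n-1}$ has positive
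measure. For $n_1>\dots>n_l$, induction gives
$\pi(b_{n_1}\cdots b_{n_l})\in U_{n_l-1}\subseteq U_0$. Thus every such
product lies in $A$.
\end{proof}

\end{document}
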